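\documentclass[12pt]{amsart}
\usepackage{amssymb,times,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Wh}{Wh}

\title{Circle actions and Novikov homology of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the homological Bieri--Neumann--Strebel--Renz invariants of a compact K\"ahler manifold in all
degrees. The classes in $H^1(X;\R)$ whose Novikov homology over the completed group ring of $\pi_1(X)$ is
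non-zero in some degree $\leq k$ form a finite union of linear subspaces pulled back from complex tori.
For $k=1$ this is due to Delzant. We deduce that the quotient of a compact K\"ahler manifold by an arbitrary
smooth free circle action is homologically a mapping torus, and that in high dimensions it fibers over the
circle under hypotheses on its fundamental group alone.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a question which Taubes asked for products $S^1\times M^3$:
\begin{problem}
Suppose that the circle acts smoothly and freely on a closed symplectic manifold $X$. Does the quotient $M$
fiber over the circle?
\end{problem}
It does if the action preserves the symplectic form~\cite{FGM}. Without this assumption, Kotschick~\cite{K}
excluded contractible orbits in dimension four, and Friedl and Vidussi~\cite{FV1,FV2} later gave a positive
answer in that dimension. These proofs depend on Seiberg--Witten theory and have no counterpart in higher
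dimensions, compare~\cite{HPT}.

We treat K\"ahler manifolds of any dimension, with no compatibility between the action and the K\"ahler
structure. Our closed manifolds are connected. Call a connected CW complex with fundamental group $K$
{\it homologically finite} if the chain complex of its universal covering is $\Z K$-homotopy equivalent to a
finite complex of finitely generated projective modules. In particular, its homology is then finitely generated.

\begin{thm}\label{t:circle}
Let $M$ be the quotient of a compact K\"ahler manifold by a smooth free circle action. Then $b_1(M)>0$, and
for every primitive class $\theta\in H^1(M;\Z)$ outside a finite union of proper linear subspaces of
$H^1(M;\R)$ the infinite cyclic covering $M_\theta$ is homologically finite.

If moreover $\pi_1(M_\theta)$ is finitely presented, then $M_\theta$ is finitely dominated. If in addition
$\dim M\geq 7$ and $\Wh(\pi_1(M))=0$, then $\theta$ is the class of a smooth fibration $M\to S^1$.
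\end{thm}

The hypotheses on the fundamental group hold, for instance, when $\pi_1(M)$ is torsion-free nilpotent.

Theorem~\ref{t:circle} follows from a statement about all compact K\"ahler manifolds, which is the main result
of this paper. Let $X$ be a closed manifold with fundamental group $\pi$ and universal covering $\tX$. For a
non-zero $\xi\in H^1(X;\R)$, the Novikov ring $\Lambda_\xi$ consists of the formal sums
$\sum_{g\in\pi}n_g\,g$ with $n_g\in\Z$ whose support contains, for each $t\in\R$, only finitely many $g$ with
$\xi(g)\geq t$. Put
$$
HN_i(X;\xi)=H_i\bigl(\Lambda_\xi\otimes_{\Z\pi}C_*(\tX)\bigr)\ ,\qquad
\Sigma^k(X)=\{\xi\neq 0\mid HN_i(X;\xi)=0\ \textrm{ for all } i\leq k\}\ .
$$
We write $\Sigma^\infty(X)$ for the set of $\xi$ for which all these groups vanish. Novikov homology is the
basic obstruction to representing $\xi$ by a closed form without zeros. Up to a sign convention, the sets
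$\Sigma^k(X)$ are the homological Bieri--Neumann--Strebel--Renz invariants of $X$, see~\cite{BNS,BR,FGS}.

\begin{thm}\label{t:main}
Let $X$ be a compact K\"ahler manifold and $0\leq k\leq\infty$. There are finitely many holomorphic maps
$q_j\colon X\to B_j$ to complex tori, surjective on fundamental groups, such that
$$
H^1(X;\R)\setminus\Sigma^k(X)=\{0\}\cup\bigcup_j q_j^*H^1(B_j;\R)\ .
$$
Each $q_j$ has a fiber of complex codimension at most $k$ in $X$.
\end{thm}

So $\Sigma^k(X)$ is invariant under complex scalars, and it is either empty, or else connected and dense.
In Section~\ref{s:hol} we also derive the following consequence for K\"ahler groups.

\begin{cor}\label{c:groups}
Let $\pi$ be the fundamental group of an aspherical compact K\"ahler manifold. For each $k$ there are
finitely many epimorphisms $\pi\to\Z^{2g_j}$, induced by holomorphic maps to tori, such that a subgroup
containing $[\pi,\pi]$ is of type $FP_k$ if and only if its image in every $\Z^{2g_j}$ has finite index.
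\end{cor}

For $k=1$ Theorem~\ref{t:main} is due to Delzant~\cite{De}, who used Simpson's Lefschetz theorem~\cite{Si} to
show, more precisely, that the subspaces come from fibrations over hyperbolic orbicurves. For $k\geq 2$ the
results we know of bound $\Sigma^k(X)$ from one side. Papadima and Suciu~\cite{PS} bound it from above by means
of the cohomology jump loci, whose linearity goes back to Green and Lazarsfeld~\cite{GL}. Llosa Isenrich and
Py~\cite{LP} bound it from below by means of holomorphic one-forms with isolated zeros. Related results, for
local systems of finite rank and for perverse sheaves on the Albanese torus, are in~\cite{Schr,DHL}.
Theorem~\ref{t:main} is a linearity theorem in which the coefficients are the full integral group ring.

In Section~\ref{s:flows} we compute Novikov homology from a flow that has no orbits connecting its zeros. In
Section~\ref{s:hol} we apply this to gradient flows of holomorphic one-forms. That a generic choice of phase
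removes all connecting orbits is the classical idea behind Lefschetz thimbles, developed for closed one-forms
by Kontsevich and Soibelman~\cite{KS}. What we add is that a single such flow computes the Novikov homology of
many different classes. Section~\ref{s:circle} contains the proof of Theorem~\ref{t:circle}.

Our results are homological. We do not prove the analogue of Theorem~\ref{t:main} for the homotopical
invariants, and we do not know whether the hypothesis of finite presentation in Theorem~\ref{t:circle} can be
dropped.

\section{Flows without connecting orbits}\label{s:flows}

In this section $X$ is any closed Riemannian manifold. A {\it height function} for $\xi$ is a primitive
$h\colon\tX\to\R$ of the lift of a closed one-form representing $\xi$. It is Lipschitz and satisfies
$h(gx)=h(x)+\xi(g)$. We begin with two standard facts, cf.~\cite{FGS}.

\begin{lem}\label{l:lim}
There is an exact sequence, with limits taken as $t\to-\infty$,
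$$
0\longrightarrow{\varprojlim}^1\, H_{i+1}(\tX,\{h<t\})\longrightarrow HN_i(X;\xi)\longrightarrow
\varprojlim H_i(\tX,\{h<t\})\longrightarrow 0\ .
$$
\end{lem}
\begin{proof}
Triangulate $X$, and let $\tX_t$ be the largest subcomplex of $\tX$ contained in $\{h<t\}$. Then
$\Lambda_\xi\otimes C_*(\tX)$ is the inverse limit of the complexes $C_*(\tX,\tX_t)$, and the maps in this
tower are surjective. This gives the sequence with $\tX_t$ in place of $\{h<t\}$. There is a constant $c$ with
$\{h<t-c\}\subset\tX_t$ for all $t$, so the two towers of homology groups have the same $\varprojlim$ and
${\varprojlim}^1$.
\end{proof}

\begin{lem}\label{l:open}
The set $\Sigma^k(X)$ is open.
\end{lem}
\begin{proof}
We may assume that $k$ is finite. If $\xi\in\Sigma^k(X)$, the free complex $\Lambda_\xi\otimes C_*(\tX)$ has a
chain contraction in degrees $\leq k$. Truncating its matrix entries gives $\Z\pi$-linear maps $D$ such that,
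in degrees $\leq k$, the entries of $P=1-\partial D-D\partial$ are supported in $\{\xi<0\}$. These supports are
finite, so the same holds for all $\xi'$ near $\xi$. Then $1-P$ is invertible over $\Lambda_{\xi'}$ in degrees
$\leq k$ and commutes with $\partial$. Every cycle $z$ in these degrees equals $\partial D(1-P)^{-1}z$.
\end{proof}

Let $v$ be a smooth vector field on $X$ whose zero set $Z$ is locally path connected. Denote the lifted flow
on $\tX$ by $\varphi_s$, and the set of connected components of the preimage of $Z$ by $\mathcal C$. The
stabilizer of each $C\in\mathcal C$ acts cocompactly on $C$. By compactness, points of $Z$ that are close
together are joined by paths of small diameter in $Z$. Hence there is an $\epsilon>0$ such that the closed
$\epsilon$-neighbourhoods of the different $C\in\mathcal C$ are disjoint.

A {\it connecting orbit} is a non-constant orbit of $v$ whose distance from $Z$ tends to zero in both time
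directions. Adapting the terminology of~\cite{FKLZ}, we call a closed one-form $\eta$ a {\it Lyapunov form}
for $v$ if $\eta(v)<0$ outside $Z$, and the primitive $h$ of $\eta$ on $\tX$ is constant on each
$C\in\mathcal C$. Define the stable set of $C$ and its local homology by
$$
S(C)=\{x\in\tX\mid d(\varphi_s(x),C)\to 0\ \textrm{ as } s\to+\infty\}\ ,\qquad
L_i(C)=H_i(\tX,\tX\setminus S(C))\ .
$$
These groups depend on $v$, but they do not involve any one-form.

\begin{prop}\label{p:split}
Suppose that $v$ has no connecting orbits. Let $\eta$ be a Lyapunov form for $v$ with class $\xi\neq 0$ and
primitive $h$. Then for all $t\in\R$
\begin{equation}\label{e:split}
H_i(\tX,\{h<t\})\cong\bigoplus_{h(C)\geq t}L_i(C)\ ,
\end{equation}
and the maps induced by increasing $t$ are the projections. Consequently $HN_i(X;\xi)=0$ if and only if
$L_i(C)=0$ for all $C\in\mathcal C$.
\end{prop}
\begin{proof}
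If $h$ is bounded on a half-orbit, then $\eta(v)$ is integrable along it. It is also a Lipschitz function of
time, so it tends to zero. As $X$ is compact, the half-orbit approaches the preimage of $Z$, and by the choice
of $\epsilon$ it approaches a single $C$. Along it $h$ tends to $h(C)$. It follows that the closed set
$$
S_t=\{x\in\tX\mid h(\varphi_s(x))\geq t\ \textrm{ for all } s\geq 0\}
$$
is the disjoint union of the $S(C)$ with $h(C)\geq t$. It also follows that $h$ is unbounded on every
non-constant orbit, since there are no connecting orbits.

We claim that each of these $S(C)$ is open in $S_t$. If not, there are points $x_m\in S_t\setminus S(C)$
converging to a point of $S(C)$. After passing to a subsequence, we find points $y_m$ on the forward orbits of
the $x_m$ with $d(y_m,C)\to 0$. The forward orbit of $y_m$ approaches a different component. So there is a
first time $s_m>0$ at which $z_m=\varphi_{s_m}(y_m)$ has distance $\epsilon$ from $C$. Since $v$ is Lipschitz
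and vanishes on $C$, we have $s_m\to\infty$.

The stabilizer of $C$ preserves $h$, because $h$ is constant on $C$, and hence it preserves $S_t$. Translating
the $z_m$ by elements of this stabilizer and passing to a subsequence again, we may assume that they converge
to a point $z\in S_t$ with $d(z,C)=\epsilon$. The orbit of $z$ is not constant. On its forward half $h$ is
bounded, because $z\in S_t$. Its backward half stays within distance $\epsilon$ of $C$, because
$s_m\to\infty$, so $h$ is bounded there too. This contradiction proves the claim.

Thus the $S(C)$ with $h(C)\geq t$ form a locally finite family of disjoint closed sets, and they have pairwise
disjoint open neighbourhoods. By excision, the maps induced by inclusions give an isomorphism
$$
H_i(\tX,\tX\setminus S_t)\longrightarrow\bigoplus_{h(C)\geq t}L_i(C)\ .
$$
The complement of $S_t$ is the increasing union of the open sets $\varphi_{-s}(\{h<t\})$ with $s\geq 0$. The
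inclusion of $\{h<t\}$ into each of them is a homotopy equivalence, with homotopy inverse $\varphi_s$.
Therefore $\{h<t\}\subset\tX\setminus S_t$ induces an isomorphism on homology. This proves~\eqref{e:split} and
its compatibility with changing $t$.

The maps in the tower are surjective, so its ${\varprojlim}^1$ vanishes, and its inverse limit vanishes only
if all its terms do. The last assertion now follows from Lemma~\ref{l:lim}.
\end{proof}

\section{Holomorphic one-forms}\label{s:hol}

From now on $X$ is a compact K\"ahler manifold of complex dimension $n$. Holomorphic one-forms on $X$ are
closed, and $\alpha\mapsto[\re\alpha]$ is a real isomorphism from $V=H^0(X,\Omega^1)$ to $H^1(X;\R)$. We
identify these spaces and write $HN_i(\alpha)$ for $HN_i(X;[\re\alpha])$. The zero set $Z(\alpha)$ is
analytic, hence locally path connected.

\begin{lem}\label{l:phase}
Let $0\neq\alpha\in V$. For all but countably many $\lambda\in\C$ with $|\lambda|=1$, the vector field
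$v=-\grad\re(\lambda\alpha)$ has no connecting orbits. If $\re\lambda>0$, then $\re\alpha$ is a Lyapunov form
for $v$.
\end{lem}
\begin{proof}
The zero set of $v$ is $Z(\alpha)$. We have $\re(\lambda\alpha)(v)=-|v|^2$ and
$\im(\lambda\alpha)(v)=-\re(\lambda\alpha)(Jv)=\langle v,Jv\rangle=0$. Thus
\begin{equation}\label{e:ray}
\alpha(v)=-\bar\lambda\,|v|^2\ .
\end{equation}
Let $f\colon\tX\to\C$ be a primitive of $\alpha$. A holomorphic function is constant on each connected
component of its critical set, so~\eqref{e:ray} gives the second assertion. It also shows that the lift of a
connecting orbit joins two components on which the values of $f$ differ by a non-zero real multiple of
$\bar\lambda$. As there are only countably many components, this happens for only countably many $\lambda$.
\end{proof}

Call a complex subspace $W\subset V$ {\it rational} if, as a subspace of $H^1(X;\R)$, it is defined over $\Q$.
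The image of $H_1(X;\Z)$ in $W^*$ is then a lattice. The quotient is a complex torus $B_W$, and integration
defines a holomorphic map $q_W\colon X\to B_W$. This map is surjective on fundamental groups, and
$W=q_W^*H^0(B_W,\Omega^1)$.

\begin{lem}\label{l:finite}
Let $W\neq 0$ be rational. There are finitely many proper rational subspaces of $W$, including $0$, such that
$q_W(Z(\alpha))$ is finite for all $\alpha$ in the complement $W^\circ$ of their union.
\end{lem}
\begin{proof}
By Remmert's proper mapping theorem,
$$
\mathcal Z=\{(q_W(x),[\alpha])\mid x\in Z(\alpha)\}\subset B_W\times\bP(W)
$$
is analytic. Its fiber over $[\alpha]$ is $q_W(Z(\alpha))$. By the semicontinuity of fiber dimension and
Remmert's theorem again, the set $N\subset\bP(W)$ over which this fiber is infinite is a closed analytic subset.

Suppose that $[\alpha]\in N$. Then $q_W$ is non-constant on some irreducible component of $Z(\alpha)$. Let $Y$
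be a resolution of this component. The kernel $W_Y$ of the pullback map $W\to H^0(Y,\Omega^1)$ is a proper
complex subspace containing $\alpha$. By the maximum principle, a closed holomorphic one-form on $Y$ vanishes
if its real part is exact. So $W_Y$ is the intersection of $W$ with the kernel of $H^1(X;\R)\to H^1(Y;\R)$,
and hence it is rational.

Thus $N$ is covered by the projectivizations of the countably many proper rational subspaces of $W$. By
Baire's theorem, each of the finitely many irreducible components of $N$ lies in one of them.
\end{proof}

The next Lemma compares two different cohomology classes by means of the same flow.

\begin{lem}\label{l:const}
For each $i$, the group $HN_i(\alpha)$ vanishes either for all $\alpha\in W^\circ$, or for none.
\end{lem}
\begin{proof}
The set $W^\circ$ is connected, being the complement of finitely many proper complex subspaces. So it suffices
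to show that the vanishing of $HN_i$ is locally constant on it.

Fix $\alpha\in W^\circ$. Choose disjoint small balls in $B_W$ around the finitely many points of
$q_W(Z(\alpha))$, and let $U\subset X$ be the preimage of their union. On $U$ every $\beta\in W$ has a
holomorphic primitive $g_\beta$, which we choose to depend linearly on $\beta$. Let $\rho$ be a smooth function
with compact support in $U$ that equals $1$ on an open neighbourhood $U_0$ of $Z(\alpha)$. For $\alpha'\in W$
and $|\lambda|=1$ put
$$
v=-\grad\re(\lambda\alpha')\ ,\qquad \eta=\re\alpha+d\bigl(\rho\,\re g_{\alpha'-\alpha}\bigr)\ .
$$
Then $\eta$ is cohomologous to $\re\alpha$, and it agrees with $\re\alpha'$ on $U_0$.

As $(\alpha',\lambda)\to(\alpha,1)$, the function $\eta(v)$ converges uniformly to $-|\re\alpha|^2$, which is
negative on the compact set $X\setminus U_0$. So for all $(\alpha',\lambda)$ near $(\alpha,1)$ we have
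$\eta(v)<0$ outside $U_0$, and in particular $Z(\alpha')\subset U_0$. By Lemma~\ref{l:phase}, $\re\alpha'$ is a
Lyapunov form for $v$. Since $\eta=\re\alpha'$ on $U_0$, so is $\eta$.

Given such an $\alpha'$, use Lemma~\ref{l:phase} to choose $\lambda$ near $1$ for which $v$ has no connecting
orbits. By Proposition~\ref{p:split}, applied to $\eta$ and to $\re\alpha'$, each of the conditions
$HN_i(\alpha)=0$ and $HN_i(\alpha')=0$ is equivalent to the vanishing of all the groups $L_i(C)$ of $v$.
\end{proof}

For the statement about fibers in Theorem~\ref{t:main} we need an index estimate of Andreotti--Frankel type.
For isolated zeros, compare~\cite{LP}.

\begin{lem}\label{l:index}
If $\alpha\neq 0$ and $\dim_\C Z(\alpha)\leq m$, then $HN_i(\alpha)=0$ for $i<n-m$.
\end{lem}
\begin{proof}
By~\cite{Dem}, a compact analytic subset of dimension $\leq m$ has a strongly $(m+1)$-complete neighbourhood.
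In particular, near $Z(\alpha)$ there is a smooth function $\psi$ whose Levi form has at least $n-m$ positive
eigenvalues at every point. Let $\rho$ be a cut-off function equal to $1$ near $Z(\alpha)$. For small
$\delta>0$, all zeros of $\re\alpha-\delta\,d(\rho\psi)$ lie in the interior of $\{\rho=1\}$. There the Levi
form of a local primitive is that of $-\delta\psi$, so it has at least $n-m$ negative eigenvalues. Add a small
exact form to make the zeros nondegenerate while keeping this property.

At a zero, the Hessian $Q$ satisfies $Q(u)+Q(Ju)<0$ for all non-zero $u$ in a complex subspace $E$ of dimension
$n-m$. If $Q\geq 0$ on a real subspace $E'\subset E$, then $E'\cap JE'=0$, so $\dim_\R E'\leq n-m$. Hence the
index is at least $n-m$. The groups $HN_*(\alpha)$ are computed by the Novikov complex, which is free on the
zeros and graded by their indices~\cite{La}. The Lemma follows.
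\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume $V\neq 0$. Apply Lemma~\ref{l:finite} to $V$, then to each of the non-zero subspaces it
produces, and so on. Dimensions drop at every step, so we obtain a finite collection $\mathcal A$ of non-zero
rational subspaces. Every $\alpha\neq 0$ lies in $W^\circ$ for some $W\in\mathcal A$, namely for any $W$ of
least dimension among those containing it.

By Lemma~\ref{l:const}, each $W^\circ$ is either contained in $\Sigma^k(X)$ or disjoint from it. In the second
case all of $W$ is disjoint from $\Sigma^k(X)$, because $W^\circ$ is dense in $W$ and $\Sigma^k(X)$ is open by
Lemma~\ref{l:open}. So the complement of $\Sigma^k(X)$ is the union of $0$ and the subspaces $W$ of the second
kind. We take the corresponding maps $q_W$ as the $q_j$.

For such a $W$ and $\alpha\in W^\circ$ we have $HN_i(\alpha)\neq 0$ for some $i\leq k$. Therefore $Z(\alpha)$
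is non-empty, and by Lemma~\ref{l:index} it has a component of dimension at least $n-k$. By
Lemma~\ref{l:finite}, this component lies in a fiber of $q_W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:groups}]
For aspherical $X$, Sikorav's theorem identifies $\Sigma^k(X)$ with the cone on the Bieri--Renz invariant
$\Sigma^k(\pi;\Z)$, see~\cite{Bi,FGS}. The sign convention is immaterial, since $\Sigma^k(X)=-\Sigma^k(X)$ by
Theorem~\ref{t:main}. By~\cite{BR}, a subgroup $K\supset[\pi,\pi]$ is of type $FP_k$ if and only if every
non-zero class vanishing on $K$ lies in this cone. By Theorem~\ref{t:main}, this means that for every $j$ no
non-zero class in $H^1(B_j;\R)$ vanishes on the image of $K$. Equivalently, this image has finite index in
$\pi_1(B_j)$.
\end{proof}

Formula~\eqref{e:split} also shows that $\Sigma^k(X)$, which is a homotopy invariant, decides exactly when a
Lefschetz theorem holds for the level sets of a pluriharmonic function.

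\begin{prop}\label{p:lef}
Let $0\neq\alpha\in V$, let $h\colon\tX\to\R$ be a primitive of $\re\alpha$, and let $t$ be a regular value of
$h$. Then $[\re\alpha]\in\Sigma^k(X)$ if and only if $H_i(\tX,h^{-1}(t))=0$ for all $i\leq k$.
\end{prop}
\begin{proof}
By the Mayer--Vietoris sequence,
$$
H_i(\tX,h^{-1}(t))\cong H_i(\tX,\{h<t\})\oplus H_i(\tX,\{h>t\})\ .
$$
If $[\re\alpha]$ lies in $\Sigma^k(X)$, then so does its negative. Both summands then vanish for $i\leq k$, by
Lemma~\ref{l:phase} and Proposition~\ref{p:split} applied to $\pm\alpha$. Conversely, if the first summand
vanishes, then $L_i(C)=0$ whenever $h(C)\geq t$. Every $C$ has a translate with this property, so
$HN_i(\alpha)=0$.
\end{proof}

\begin{rem}
Theorem~\ref{t:main} fails for symplectic manifolds. Let $N$ be a closed oriented three-manifold whose Thurston
norm ball has both fibered and non-fibered top-dimensional faces. Then $S^1\times N$ is symplectic.
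By~\cite{BNS}, the complement of $\Sigma^1(S^1\times N)$ lies in the hyperplane $H^1(N;\R)$ and contains a
non-empty open subset of it, but not all of it.
\end{rem}

\section{Circle actions on K\"ahler manifolds}\label{s:circle}

Let $\R/\Z$ act smoothly and freely on the compact K\"ahler manifold $X$, with generating vector field $R$ and
quotient $M$. Let $\sigma\in H_1(X;\R)$ be the class of an orbit. The Gysin sequence identifies $H^1(M;\R)$
with the annihilator $\sigma^\perp\subset H^1(X;\R)$.

Averaging a K\"ahler form over the action gives an invariant closed form $\omega$ in the K\"ahler class. The
form $i_R\omega$ is closed and descends to $M$. Denote its class by $\theta_\omega$. Averaging can destroy
nondegeneracy, so $i_R\omega$ may have zeros. The next Proposition shows that Novikov homology does not detect
them. Its first assertion is well known, cf.~\cite{LO}.

\begin{prop}\label{p:action}
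The class $\sigma$ is non-zero. The complement of $\Sigma^\infty(M)$ in $H^1(M;\R)$ is a finite union of linear
subspaces, none of which contains $\theta_\omega$.
\end{prop}
\begin{proof}
The class $\theta_\omega$ is the integral of $[\omega]$ along the fibers. If it vanished, then $[\omega]$ would
be pulled back from $M$, which is impossible since $[\omega]^n\neq 0$. So $\theta_\omega=[\re\alpha]$ for a
non-zero $\alpha\in V$.

For an invariant closed one-form $\beta$ the function $\beta(R)$ is constant, with value
$\langle[\beta],\sigma\rangle$. Integrating the identity $i_R(\beta\wedge\omega^n)=0$ gives
\begin{equation}\label{e:dual}
\langle[\beta],\sigma\rangle\int_X\omega^n=n\int_X\beta\wedge i_R\omega\wedge\omega^{n-1}\ .
\end{equation}
The right-hand side depends only on cohomology classes. For $[\beta]=[\im\alpha]$ it is non-zero by the
Hodge--Riemann relations. Therefore
\begin{equation}\label{e:nonzero}
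\langle[\im\alpha],\sigma\rangle\neq 0\ .
\end{equation}

Suppose that $\langle\xi,\sigma\rangle\neq 0$. An invariant representative of $\xi$ is then a Lyapunov form for
$R$ or for $-R$. These fields have no zeros, so $\xi\in\Sigma^\infty(X)$ by Proposition~\ref{p:split}. Hence
the subspaces $W_j=q_j^*H^1(B_j;\R)$ given by Theorem~\ref{t:main} for $k=\infty$ all lie in $\sigma^\perp$.
They are complex subspaces. If one of them contained $[\re\alpha]$, it would also contain $[\im\alpha]$,
contrary to~\eqref{e:nonzero}.

It remains to check that $\Sigma^\infty(M)=\Sigma^\infty(X)\cap\sigma^\perp$. As $\sigma\neq 0$, the orbits have
infinite order in $\pi_1(X)$, and so $\tX\to\tM$ is a bundle with fiber $\R$. A height function on $\tM$ pulls
back to one on $\tX$, and the two towers of relative homology groups in Lemma~\ref{l:lim} are isomorphic. So
the Novikov homology of $M$ vanishes if and only if that of $X$ does.
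\end{proof}

We shall use the following criterion, due to Ranicki~\cite{R} and, in this generality, to Sch\"utz~\cite{Schu},
see also~\cite{BR,FGS}. A connected regular covering of a finite complex $Y$ with free abelian deck group is
homologically finite if and only if every non-zero class in $H^1(Y;\R)$ that vanishes on the covering lies in
$\Sigma^\infty(Y)$.

\begin{proof}[Proof of Theorem~\ref{t:circle}]
We have $b_1(M)>0$ because $\theta_\omega\neq 0$. The subspaces in Proposition~\ref{p:action} are proper
because they do not contain $\theta_\omega$. If the primitive class $\theta$ lies in none of them, then
$\theta$ and $-\theta$ are both in $\Sigma^\infty(M)$. By the criterion, $M_\theta$ is homologically finite.

By a theorem of Wall~\cite{W}, a homologically finite complex with finitely presented fundamental group is
finitely dominated. Finally, let $M_\theta$ be finitely dominated and $\dim M\geq 6$. By the fibering theorem of
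Farrell~\cite{F} and Siebenmann~\cite{Sie}, the only obstruction to representing $\theta$ by a smooth fibration
is then an element of $\Wh(\pi_1(M))$.
\end{proof}

\begin{cor}
Let $X$ be a compact K\"ahler manifold of complex dimension at least four with solvable fundamental group. The
quotient of $X$ by any smooth free circle action has a finite covering that fibers over the circle.
\end{cor}
\begin{proof}
By~\cite{De}, the group $\pi_1(X)$ is virtually nilpotent, and hence so is its quotient $\pi_1(M)$. Pass to a
finite covering of $M$ with torsion-free nilpotent fundamental group, and to the induced covering of $X$, which
is again K\"ahler. Every subgroup of this group is finitely presented, and its Whitehead group
vanishes~\cite{FH}. Now apply Theorem~\ref{t:circle}.
\end{proof}

For projective manifolds the smooth action determines a holomorphic map with the homological finiteness
property of a fiber bundle.

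\begin{thm}\label{t:proj}
Let $X$ be a complex projective manifold with a smooth free circle action. There is a holomorphic map
$q\colon X\to B$ to an Abelian variety, surjective on fundamental groups, such that the orbits map to non-zero
classes in $H_1(B;\Z)$, and the pullback to $X$ of the universal covering of $B$ is homologically finite.
\end{thm}
\begin{proof}
Choose the K\"ahler class to be integral, and keep the notation of the proof of Proposition~\ref{p:action}.
Let $W$ be the orthogonal complement of $\sum_jW_j$ with respect to the polarization
$\int_X\beta\wedge\gamma\wedge\omega^{n-1}$ of $H^1(X;\R)$. This is a rational complex subspace which meets
each $W_j$ only in $0$. Take $q=q_W$. Its target is a quotient of the Albanese variety, and by the criterion
above the covering in question is homologically finite.

Since $W_j\subset\sigma^\perp$ for all $j$, formula~\eqref{e:dual} shows that $\theta_\omega=[\re\alpha]$ lies
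in $W$. Hence so does $[\im\alpha]$, and~\eqref{e:nonzero} gives $q_*\sigma\neq 0$.
\end{proof}

\end{document}
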